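\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rk}{rank}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Anderson transition at the spectral edge]
{The Anderson transition at the spectral edge on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

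\begin{abstract}
We consider the Anderson model on the Cayley graph of an arbitrary infinite,
finitely generated group, with a single site density which is bounded above
and below on an interval. We determine the spectral type near the bottom of
the spectrum for all values of the coupling constant but one. The exceptional
value $\lambda_c$ is given by an annealed sum over walks. For
$\lambda>\lambda_c$ the spectrum near the edge is pure point. For
$\lambda<\lambda_c$ it is purely absolutely continuous on a whole interval
reaching the edge. The critical coupling vanishes if and only if the group is
amenable. In particular, every non-amenable Cayley graph carries an interval
of purely absolutely continuous spectrum at weak disorder.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a random Schr\"odinger operator close to its lower edge is
produced by rare regions in which the potential is unusually small. In
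Euclidean space these regions are too far apart to communicate, and the edge
is localised at every strength of the disorder, see e.g.~\cite{ASFH}. This
picture has recently been extended to graphs of Ahlfors regular volume growth
\cite{SWZ}.

On regular trees the situation is different. Absolutely continuous spectrum at
weak disorder was found there by Klein \cite{Klein}. Aizenman and Warzel
\cite{AW11,AW13} showed that it reaches the spectral edge if the potential is
bounded and weak, because the number of distant regions outweighs the decay of
the tunnelling amplitude. The disorder strength at which the edge localises is
discussed in the physics literature, cf.~\cite{BST}. For recent results on the
phase diagram on trees see \cite{AL,DS}.

The possible relevance of this resonance mechanism for graphs with loops was
pointed out in \cite[\S 2.5]{AW13}, and a conditional criterion for continuous
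spectrum on transitive graphs was given in \cite{AW16}. Becker and Oltman
\cite{BO} obtained purely absolutely continuous spectrum on certain sets of
energies for hyperbolic square lattices. For $\mathbb Z^d$, $d\ge3$, an
interval of such spectrum is constructed in \cite{OAI}. All these
delocalisation results for concrete graphs concern particular geometries.

In the present paper we ask for which Cayley graphs and which coupling
constants the spectral edge is localised. We answer this question, with no
assumption on the group, apart from a single critical value of the coupling.
It turns out that localisation of the edge at arbitrarily weak disorder
characterises amenability.

Our upper bounds on the Green function rest on a percolation argument. The
sites with small potential form subcritical clusters. Small clusters cannot
support low eigenvalues, while large ones are exponentially unlikely. This
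dichotomy was used to prove Lifshitz tails on Cayley graphs in \cite{AV},
following \cite{KM}. We combine it with the fractional moment method of
\cite{AM,Aizenman}. For delocalisation we follow the principle of \cite{AW13}
that a real Green function is incompatible with an abundance of resonances.
Its implementation on trees uses the factorisation of the Green function and
the independence of subtrees. We replace the former by an approximate
supermultiplicativity and the latter by a counting argument. Both are valid on
any graph of bounded degree.

The results are stated in the next section. Sections~\ref{s-upper}
and~\ref{s-lower} contain upper and lower bounds on the Green function.
Section~\ref{s-res} deals with resonances, and in Section~\ref{s-proofs} the
theorems are proven.

\section{Definitions and results}\label{s-results}

Let $\Gamma$ be an infinite group with unit $o$ and a finite symmetric set of
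generators not containing $o$. We identify $\Gamma$ with its Cayley graph,
which has degree $k$ and on which $\Gamma$ acts by left translations. The word
length is $|x|$ and $B_r=\{x: |x|\le r\}$. Let $A$ be the adjacency operator
on $\ell^2(\Gamma)$ and $\rho=\|A\|\in[1,k]$. By Kesten's theorem
\cite{Kesten}, $\rho=k$ if and only if $\Gamma$ is amenable.

Let $U_x$, $x\in\Gamma$, be i.i.d.\ random variables with values in $[0,1]$
and a density $f$ satisfying
\[
0<f_-\le f\le f_+<\infty\quad\text{on }[0,1].
\]
Their joint law is $\PP$. For $\lambda>0$ the \emph{Anderson model} is
\[
H=\rho-A+\lambda U .
\]
The usual Weyl sequence argument gives
$[0,\lambda]\subset\spec H\subset[0,\infty)$ almost surely. For
$\Lambda\subset\Gamma$ and $z=E+i\eta$, $\eta>0$, let $G_\Lambda$ be the
resolvent at $z$ of the restriction of $H$ to $\ell^2(\Lambda)$, extended by
zero. It is a symmetric matrix. We put $G=G_\Gamma$.

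\begin{definition}
For a nearest neighbour walk $\gamma=(\gamma_0,\dots,\gamma_n)$ of length
$|\gamma|=n$ let
\[
w_\lambda(\gamma)=\prod_{i=1}^n\frac1{\rho+\lambda U_{\gamma_i}},
\qquad
Z_n(\lambda)=\sum_{\gamma_0=o,\ |\gamma|=n}\EE\, w_\lambda(\gamma).
\]
The \emph{critical coupling} is
\[
\lambda_c=\sup\{\lambda\ge0 : Z_n(\lambda)>1\text{ for some }n\},
\qquad \sup\emptyset:=0.
\]
\end{definition}

Note that $Z_n$ is non-increasing in $\lambda$. Such sums are familiar from
the theory of annealed random walks in random potentials, cf.~\cite{IV}.

\begin{theorem}\label{t-loc}
Let $\lambda>\lambda_c$. There are $E_0,c>0$ and $s\in(0,1)$ such that
\begin{equation}\label{e-fm}
\sup_{0\le E\le E_0,\ 0<\eta\le1}\ \sum_{y\in\Gamma}
e^{c|y|}\,\EE|G(o,y;E+i\eta)|^s<\infty .
\end{equation}
Almost surely the spectrum of $H$ in $[0,E_0]$ is pure point.
\end{theorem}

\begin{theorem}\label{t-ac}
Let $0<\lambda<\lambda_c$. There is $E_0>0$ such that almost surely
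$\Im G(x,x;E+i0)>0$ for all $x$ and Lebesgue almost all $E\in[0,E_0]$, and the
spectrum of $H$ in $[0,E_0]$ is purely absolutely continuous.
\end{theorem}

\begin{corollary}\label{c-amenable}
If $\Gamma$ is amenable then $\lambda_c=0$. Otherwise
\[
0<\frac{k-\rho}{\EE U_o}\le\lambda_c<\infty .
\]
Hence $\Gamma$ is amenable if and only if, for every $\lambda>0$, the spectrum
of $H$ is almost surely pure point in some neighbourhood of its lower edge.
\end{corollary}

\begin{remark}
No hyperbolicity, planarity, large degree or large girth is assumed. For
instance, Theorem~\ref{t-ac} applies to every Cayley graph of a surface group,
of $F_2\times\mathbb Z^d$, or of $SL_3(\mathbb Z)$. Theorem~\ref{t-loc}
applies for all $\lambda>0$ to lamplighter groups, although they have
exponential growth. If the graph is bipartite, the same results hold at the
upper spectral edge, with $1-U$ in place of $U$. We make no statement about
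$\lambda=\lambda_c$, nor about energies far from the edges.
\end{remark}

We shall often use the Schur complement formula. For $y\in\Lambda$,
\begin{equation}\label{e-rankone}
G_\Lambda=G_{\Lambda\setminus y}+\frac{uu^{T}}{\lambda U_y-\sigma},
\end{equation}
where $u=\delta_y+G_{\Lambda\setminus y}A\delta_y$ and the \emph{self-energy}
$\sigma=z-\rho+(AG_{\Lambda\setminus y}A)(y,y)$ do not depend on $U_y$, and
$\Im\sigma>0$.

We also have to condition the potential on rare events. For this purpose let
$\cQ(D)$ be the class of laws $Q$ on $[0,1]^\Gamma$ under which, for each $x$,
the conditional law of $U_x$ given all other coordinates has a density bounded
by $D$. The same bound then holds if one conditions only on some of the other
coordinates.

\section{Upper bounds on the Green function}\label{s-upper}

Fix $0\le\lambda'<\lambda$ and $D\ge1$. Constants in this section may depend
on these numbers and on the graph, but not on the small parameter $\eps>0$.

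Let $\Lambda$ be finite. Call $x\in\Lambda$ \emph{low} if $U_x\le\eps$, and
\emph{high} otherwise. A connected component of the set of low sites is a
\emph{trap} if it has at least five vertices. Let $\cT$ be the union of the
traps and $R=G_{\Lambda\setminus\cT}$. By the resolvent identity,
\[
G_\Lambda(x,y)=R(x,y)+\sum_{a\in\cT}(1+RA)(x,a)\,G_\Lambda(a,y),
\]
and for $a$ in a trap $K$,
\[
G_\Lambda(a,y)=\sum_{b\in K}G_\Lambda(a,b)\,(1+AG_{\Lambda\setminus K})(b,y).
\]
Removing $K$ changes neither $R$ nor the other traps, and distinct traps are
not adjacent. Iteration therefore gives the finite expansion
\begin{multline}\label{e-expansion}
G_\Lambda(x,y)=R(x,y)+\sum_{j\ge1}\sum_{K_1,\dots,K_j}\sum_{a_i,b_i\in K_i}
(1+RA)(x,a_1)\,G_{\Lambda_1}(a_1,b_1)\\
\times(ARA)(b_1,a_2)\,G_{\Lambda_2}(a_2,b_2)\cdots
G_{\Lambda_j}(a_j,b_j)\,(1+AR)(b_j,y).
\end{multline}
Here the $K_i$ are distinct traps and
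$\Lambda_i=\Lambda\setminus(K_1\cup\dots\cup K_{i-1})$.

We call the factors in \eqref{e-expansion} which contain $R$ \emph{links}. The
Neumann series for $R$ writes a link as a sum over a family of walks. These
walks avoid $\cT$, except at an endpoint labelled $a_i$ or $b_i$. Put
$w^\circ(\gamma)=\prod_{0<i<|\gamma|}(\rho+\lambda'U_{\gamma_i})^{-1}$.

\begin{lemma}\label{l-links}
There are $c_0,c_1,c_2,C>0$ such that the following holds for small $\eps$,
$s=1-c_1\eps$, $0\le E\le c_0\eps$ and $\eta\ge0$. The Neumann series for $R$
converges absolutely, $\|R\|\le C/\eps$, and each link $X$ satisfies
\begin{equation}\label{e-link}
|X|^s\le C\sum_\gamma(1-c_2\eps)^{|\gamma|}\,w^\circ(\gamma),
\end{equation}
the sum being over its family of walks.
\end{lemma}

\begin{proof}
Let $K$ be finite and connected, and let $h$ be the Perron eigenvector of the
restriction $A_K$. Then $Ah=\|A_K\|h+h'$ with $h'\ne0$ supported outside $K$,
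so $\|A_K\|<\rho$. Up to translation there are finitely many such $K$ with
$|K|\le4$. For these sets and real $e$ near zero, the entries of
$(\rho+e+\lambda'U-A_K)^{-1}$ are therefore uniformly positive and uniformly
Lipschitz in $e$. Hence, entrywise,
\[
(\rho-E+\lambda U-A_K)^{-1}\le(1+Cc_0\eps)\,
(\rho+c_0\eps+\lambda'U-A_K)^{-1}.
\]
At a high site $x$, on the other hand, if $2c_0<\lambda-\lambda'$,
\[
\frac{\rho+c_0\eps+\lambda'U_x}{\rho-E+\lambda U_x}
\le1-\frac{(\lambda-\lambda'-2c_0)\eps}{\rho+\lambda}.
\]
Choose $c_0$ so small that this gain compensates the factor $1+Cc_0\eps$.

A walk in $\Lambda\setminus\cT$ consists of visits to high sites and of
sojourns in low components with at most four vertices. Two sojourns are
separated by a high site. Summing over the walks within each sojourn, we get
\begin{equation}\label{e-domination}
\sum_{\gamma}\prod_{i=0}^{|\gamma|}\frac1{|\rho-z+\lambda U_{\gamma_i}|}
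\le2\sum_{\gamma}\prod_{i=0}^{|\gamma|}
\frac1{\rho+c_0\eps+\lambda'U_{\gamma_i}},
\end{equation}
where $\gamma$ runs over the walks in $\Lambda\setminus\cT$ with given
endpoints. The right side is bounded by the corresponding entry of
$2(\rho+c_0\eps-A)^{-1}$. This proves the first two claims.

Let $X_n$ be the sum of $w^\circ(\gamma)$ over the walks of length $n$ in the
family of $X$. By \eqref{e-domination}, $|X|\le C\sum_n(1-c\eps)^nX_n$. Either
$X_n=0$ or $X_n\ge(\rho+\lambda)^{-n}$, so
$X_n^s\le(\rho+\lambda)^{nc_1\eps}X_n$. For small $c_1$ this gives
\eqref{e-link}.
\end{proof}

The remaining factors in \eqref{e-expansion} are controlled by the standard a
priori bound of the fractional moment method \cite{AM,ASFH}. For
$a,b\in K\subset\Lambda$ it gives
\begin{equation}\label{e-apriori}
\int_{[0,\eps]^K}|G_\Lambda(a,b)|^s\prod_{x\in K}dU_x
\le\frac{C\eps^{|K|-s}}{1-s}\le C\eps^{|K|-2}.
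\end{equation}
We recall the reason, since the dependence on $s$ matters. For $a=b$ use
\eqref{e-rankone}. For $a\ne b$ fix $U_a-U_b$ and put $v=\lambda U_a$. The
block of $G_\Lambda$ on $\{a,b\}$ is $(v-\Sigma)^{-1}$ with $\Im\Sigma\ge0$.
In a unitary triangular form of $\Sigma$ with diagonal $\sigma_1,\sigma_2$,
the off-diagonal entry has modulus at most $2(\Im\sigma_1\Im\sigma_2)^{1/2}$.
So the block has norm at most $2\sum_i|v-\sigma_i|^{-1}$, and
\eqref{e-apriori} follows by integration.

From now on $c_0,c_1,c_2$ and $s$ refer to $\lambda'=0$, except in the proof
of Theorem~\ref{t-loc}.

\begin{proposition}\label{p-upper}
For small $\eps$ there is a translation invariant kernel $\Phi\ge0$, bounded
as an operator on $\ell^2(\Gamma)$, such that the following holds for
$0\le E\le c_0\eps$ and $\eta>0$.
\begin{enumerate}[\rm(a)]
\item Suppose that under $Q$ the conditional law of $U_x$ given the other
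coordinates has on $[0,\eps]$ a density bounded by $D_x\ge D$, and that
$\prod_xD_x/D\le\Theta$. Then for all $\Lambda\subset\Gamma$,
\[
\EE_Q|G_\Lambda(x,y)|^s\le\Theta\,\Phi(x,y).
\]
\item If $Q\in\cQ(D)$, $\eta\le\eps^3$, $n\ge1$ and $0<t<1$, then
\[
Q\Big\{|G(x,y)|<\frac1{\rho+\lambda}
\sum_{\gamma\colon x\to y,\ |\gamma|=n}w_\lambda(\gamma)-t\Big\}
\le\eps\Big(D|B_n|+\frac Ct\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By strong resolvent convergence and Fatou's lemma it suffices to prove bounds
which are uniform in large finite $\Lambda$. Take the $s$-th power of
\eqref{e-expansion} term by term. By \eqref{e-link} each link is bounded by an
entry of
\[
P=C\sum_{n\ge0}(1-c_2\eps)^n\rho^{-n}A^n,\qquad\|P\|\le C/\eps.
\]
Now sum over all sequences of disjoint connected sets $K_i$ with $|K_i|\ge5$,
retaining only the condition that their sites are low. The matrix
$G_{\Lambda_i}$ does not depend on the potential in $K_1,\dots,K_{i-1}$. Hence
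we may integrate successively over $K_1,K_2,\dots$ using \eqref{e-apriori}. Up
to one overall factor $\Theta$, each trap contributes
\[
V(a,b)=\sum_{K\ni a,b,\ |K|\ge5}C\eps^{-2}(D\eps)^{|K|}.
\]
A vertex lies in at most $(ek)^m$ connected sets of size $m$. So the row sums
of the symmetric kernel $V$, and hence its norm, are at most $C\eps^3$. This
proves (a) with $\Phi=\sum_{j\ge0}(PV)^jP$.

For $Q\in\cQ(D)$ the terms with $j\ge1$ give
$\EE_Q|G_\Lambda(x,y)-R(x,y)|^s\le C\eps$. Let $R_0$ be $R$ at $\eta=0$. Then
$\|R-R_0\|\le C\eta\eps^{-2}\le C\eps$, and therefore also
$\EE_Q|G_\Lambda(x,y)-R_0(x,y)|^s\le C\eps$. Outside an event of probability
$D\eps|B_n|$ there is no low site within distance $n$ of $x$. All terms of the
Neumann series for $R_0(x,y)$ are non-negative, and those of length $n$ then
add up to at least $(\rho+\lambda)^{-1}\sum_\gamma w_\lambda(\gamma)$.
Markov's inequality gives (b).
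\end{proof}

\section{Lower bounds on the Green function}\label{s-lower}

For non-negative random variables we write $X\succeq Y$ if
$Q\{X<tY\}\le Ct^c$ for all $t\in(0,1)$, with constants $C,c>0$. This relation
is transitive, with a change of constants. It implies a bound on the $L^2$
norm of $\log^+(Y/X)$.

\begin{lemma}\label{l-mobius}
Let $Q\in\cQ(D)$ and $|z|\le1$. With constants depending only on $k,\lambda$
and $D$:
\begin{enumerate}[\rm(a)]
\item $|G(a,c)|\succeq|G(a,b)G(b,c)|$ for all vertices $a,b,c$;
\item $|G(a,b)|\succeq1$ if $a$ and $b$ are adjacent.
\end{enumerate}
Moreover, let $\widehat G$ be the Green function after the potential on a
finite set $X$ has been replaced by independent variables with densities
bounded by $D'$. With constants depending also on $|X|$ and $D'$:
\begin{enumerate}[\rm(c)]
\item $|\widehat G(a,b)|\succeq|G(a,b)|$ for all $a,b$.
\end{enumerate}
\end{lemma}

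\begin{proof}
If $v\in[0,\lambda]$ has bounded density, then
$|\alpha v+\beta|\succeq|\alpha|+|\beta|$, uniformly in
$\alpha,\beta\in\mathbb C$. Indeed, this holds deterministically if
$|\beta|\ge(2\lambda+1)|\alpha|$, and otherwise the exceptional $v$ lie in an
interval of length $Ct$. By \eqref{e-rankone}, as a function of
$v=\lambda U_y$ each entry of $G$ has the form
$F(v)=(\alpha v+\beta)/(v-\sigma)$. Put
$[F]=(|\alpha|+|\beta|)/(1+|\sigma|)$. Conditioning on the other coordinates
we obtain
\begin{equation}\label{e-mobius}
|v-\sigma|\succeq1+|\sigma|,\qquad |F(v)|\succeq[F]\succeq|F(v)|.
\end{equation}
Replacing one site at a time yields (c).

For (a) take $y=b$ and $F=G(a,c)$. By \eqref{e-rankone},
\[
|G(a,b)G(b,c)|=\frac{|\alpha\sigma+\beta|}{|v-\sigma|^2}
\le[F]\,\frac{(1+|\sigma|)^2}{|v-\sigma|^2},
\]
and \eqref{e-mobius} applies.

For (b) let $X$ consist of the neighbours of $a$ and of $b$. Replace
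$\lambda U_x$ by $-2ik^2$ for one $x\in X$ after the other. Formula
\eqref{e-rankone} and the inequality $\Im\sigma>0$ remain valid, and the
latter gives $|F(-2ik^2)|\le C[F]$. Thus $|G(a,b)|\succeq|G'(a,b)|$, where
$G'$ is the final Green function. For $h=G'\delta_x$, $x\in X$, the imaginary
part of the quadratic form gives $2k^2\|h1_X\|^2\le|h(x)|$. So the entries of
$G'$ on $X$ are bounded by $1/(2k^2)$. The resolvent equation at $a$ and at
$b$ reads
\[
(\rho-z-2ik^2)^2\,G'(a,b)=1+\sum_{a'\sim a,\ b'\sim b}G'(a',b'),
\]
and the right side has modulus at least $1/2$.
\end{proof}

\begin{proposition}\label{p-chain}
There is $C_*$, depending only on $k,\lambda,D$, with the following property.
Let $n\ge1$ and $0<\alpha\le1$, and let $\eps$ be small enough, depending also
on $n$ and $\alpha$. Let $0\le E\le c_0\eps$ and $0<\eta\le\eps^3$. Suppose
that $Q\in\cQ(D)$ and that $x_0,\dots,x_N$ are vertices such that $Q$-almost
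surely
\[
\sum_{\gamma\colon x_{i-1}\to x_i,\ |\gamma|=n}w_\lambda(\gamma)\ge\alpha,
\qquad i=1,\dots,N.
\]
Then $Q\{|G(x_0,x_N)|\ge(\alpha e^{-C_*})^N\}\ge9/10$.
\end{proposition}

\begin{proof}
We have
\begin{multline*}
\log\frac{\alpha^N}{|G(x_0,x_N)|}
\le\sum_{i=2}^N\log^+\frac{|G(x_0,x_{i-1})G(x_{i-1},x_i)|}{|G(x_0,x_i)|}\\
+\sum_{i=1}^N\log^+\frac\alpha{|G(x_{i-1},x_i)|}.
\end{multline*}
By Lemma~\ref{l-mobius}(a) the terms of the first sum have expectation at most
$C$. By parts (a) and (b), applied along a walk of length $n$, the terms of
the second sum have $L^2$ norm at most $Cn$. By Proposition~\ref{p-upper}(b)
each of them is at most $\log(2\rho+2\lambda)$ outside an event of probability
$C(n,\alpha)\eps$. For small $\eps$ their expectation is thus at most
$\log(2\rho+2\lambda)+1$. Now apply Markov's inequality.
\end{proof}

\section{Resonances}\label{s-res}

For $y\ne o$ let $u_y$ and $\sigma_y$ be the vector and the self-energy in
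\eqref{e-rankone} for $\Lambda=\Gamma\setminus o$. Put
\[
g_y=G_{\Gamma\setminus o}(y,y)=\frac1{\lambda U_y-\sigma_y},\qquad
\tau_y=(A+AG_{\Gamma\setminus\{o,y\}}A)(o,y).
\]
Exchanging the roles of $o$ and $y$ defines
$\tilde u_y,\tilde\sigma_y,\tilde g_y$ and leaves the tunnelling amplitude
$\tau_y$ unchanged. By \eqref{e-rankone} the vector $\psi=G(\cdot,o)/G(o,o)$
satisfies
\begin{equation}\label{e-psi}
\psi=\tilde u_y+\psi(y)\,u_y,\qquad\psi(y)=g_y\tau_y .
\end{equation}
Here $u_y$, $\tilde u_y$ and $\tau_y$ do not depend on $U_y$. Thus $|\psi(y)|$
can be made large by tuning $U_y$, provided that $\sigma_y$ is almost real and
lies in the range of the potential. The next lemma arranges the second
condition.

\begin{lemma}\label{l-plant}
Let $\eps$ be small and $0<E\le c_0\eps$. There are $r$, $\Theta$, $\eta_0>0$
and non-degenerate intervals $I_x\subset[0,1]$, $x\in B_r$, with $I_o=[0,1]$,
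such that the following holds. Let $|y|>2r+1$ and let $U$ have a law in
$\cQ(D)$. Define $\widehat U$ by replacing $U_x$ and $U_{yx}$, $x\in B_r$, by
independent variables with density $f$ conditioned on $I_x$. Then the law of
$\widehat U$ satisfies the assumption of Proposition~\ref{p-upper}(a). For
$\eta\le\eta_0$, with probability at least $9/10$, the potential $\widehat U$
has
\begin{equation}\label{e-range}
\Re\sigma_y,\ \Re\tilde\sigma_y\in[0,3\lambda/4].
\end{equation}
\end{lemma}

\begin{proof}
Put $q=\rho/(\rho+\lambda/4)$. We take $\eps<1/4$ so small that
$c_0\eps\le\lambda/8$ and $k^{1-s}q^{2s}<1$.

Choose $r_0\ge1$ such that $\rho-A$ restricted to $B_{r_0}$ has an eigenvalue
below $E$. Let $V^*=v$ on $B_{r_0}$ and $V^*=\lambda/2$ elsewhere. By
continuity there is $v\in(0,\lambda/2)$ for which $H^*=\rho-A+V^*$ has
$\inf\spec H^*=E$. The essential spectrum of $H^*$ begins at $\lambda/2$, so
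$E$ is a simple isolated eigenvalue with a strictly positive eigenfunction.
Consequently $H^*_{\Gamma\setminus o}\ge E+2\beta$ for some $\beta>0$, and the
eigenvalue equation at $o$ becomes
\[
E-\rho+\big(A(H^*_{\Gamma\setminus o}-E)^{-1}A\big)(o,o)=v .
\]
For $x\ne o$ let $I_x=\{t\in[0,1]:|\lambda t-V^*(x)|\le\beta'\}$, with
$\beta'\le\min(\beta,\lambda/8)$. Write $B=B_r\setminus o$. For the potential
$\widehat U$ we have $\|G_B\|\le1/\beta$. By the resolvent identity and strong
convergence we can fix $\beta'$ and $\eta_0$ such that, for all large $r$,
\[
|\sigma_B-v|\le v/4,\qquad\text{where }\sigma_B=z-\rho+(AG_BA)(o,o).
\]
For $|x|>r_0$ the interval $I_x$ does not meet $[0,\eps]$. Hence
Proposition~\ref{p-upper}(a) applies to $\widehat U$, with $\Theta$
independent of $r$ and $y$.

The vector $h=G_BA\delta_o$ satisfies
$(\rho+\lambda\widehat U_x-z)h(x)=(Ah)(x)$ for $r_0<|x|\le r$. Therefore
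$\|h1_{\{|x|\ge j+1\}}\|\le q\|h1_{\{|x|\ge j\}}\|$ for $j\ge r_0$. So
$h'=1_{\{|x|=r+1\}}Ah$ has norm at most $Cq^r$. Two applications of the
resolvent identity give
\[
\tilde\sigma_y-\sigma_B=\sum_{x,x'}h'(x)\,G_{\Gamma\setminus\{o,y\}}(x,x')\,h'(x').
\]
By Proposition~\ref{p-upper}(a) and H\"older's inequality,
\[
\EE|\tilde\sigma_y-\sigma_B|^s\le\Theta\|\Phi\|\sum_x|h'(x)|^{2s}
\le C\Theta\|\Phi\|\,(k^{1-s}q^{2s})^r .
\]
For large $r$ we thus have $|\tilde\sigma_y-v|\le v/2$ with probability at
least $19/20$. The same argument applies to $\sigma_y$.
\end{proof}

Next we show that it is unlikely that many sites are ready to resonate with
$o$. Fix $z$, a finite non-empty set $S\subset\Gamma\setminus o$, an integer
$J\ge1$, and numbers $T,M\ge1$, $\kappa>0$. Put $\delta=20^{-J}/100$. A site
$y\in S$ is \emph{$t$-isolated} if $|u_y(x)|\le t$ for all
$x\in S\setminus y$. It is \emph{available} if
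\begin{enumerate}[({A}1)]
\item $y$ is $\delta$-isolated;
\item $\|\psi\|\le T\|u_y\|$, \ $|\psi(y)|\le M$ and $|\tau_y|\le M$;
\item the values of $U_y\in[0,1]$ for which $M\le|\psi(y)|\le2M$, the other
coordinates being fixed, form a set of Lebesgue measure at least $\kappa$.
\end{enumerate}

\begin{proposition}\label{p-count}
There is $C$, depending only on $J,\lambda,f_\pm$, such that for all $\nu>0$
\[
\PP\{\text{at least $\nu$ sites are available}\}
\le\frac C{\kappa\nu}+\frac{CT}M\,|S|^{1/J}(1+\log|S|).
\]
\end{proposition}

\begin{proof}
Let $\delta_j=5^j\delta$, so that $\delta_j\le4^{-j}/100$ for $j\le J$. Call a
$\delta_j$-isolated site $y$ \emph{$j$-resonant} if
\[
2^{-j}M\le|\psi(y)|\le2^{j+1}M,\qquad|g_y|\ge2^{-j},\qquad
\|\psi\|\le2^jT\|u_y\|,
\]
and \emph{$j$-loose} if
\[
\tfrac34\,2^{-j}M\le|\psi(y)|\le3\cdot2^jM,\qquad|g_y|\ge\tfrac34\,2^{-j}.
\]
Let $N_j$ be the number of $j$-resonant sites. It is non-decreasing in $j$.
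For a $j$-loose site $y$ let $\rk_j(y)$ be the number of $j$-loose sites $x$
with $\|u_x\|\ge\|u_y\|$. At most one site has rank one, and the reciprocals
of the ranks add up to at most $1+\log|S|$.

\smallskip
\emph{Step 1: changing one coordinate.} Let $j\le J$, and let $U$ and $U'$
differ only at $y$. Primes refer to $U'$. Assume
\begin{equation}\label{e-step1}
y\text{ is $j$-loose in }U',\qquad|g_y|\le2|g_y'|,\qquad
\|\psi\|\le2^jT\|u_y\|.
\end{equation}
We claim that every $x\ne y$ counted in $\rk_j'(y)$ is $(j+1)$-resonant in $U$.

By \eqref{e-rankone}, $g_xu_x=g_x'u_x'+(g_y-g_y')u_y(x)u_y$. Symmetry of the
Green function gives $g_y'u_y(x)=g_x'u_x'(y)$. With
$\beta=(g_y/g_y'-1)u_x'(y)$ it follows that
\[
g_x=g_x'\,(1+\beta u_y(x)),\qquad u_x=\frac{u_x'+\beta u_y}{1+\beta u_y(x)} .
\]
Here $|\beta|\le3\delta_j$ and $|u_y(x)|\le\delta_j$. Hence in $U$ the site
$x$ is $5\delta_j$-isolated, $|g_x|\ge2^{-j-1}$, and $\|u_x\|\ge\|u_y\|/2$.
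Finally, by \eqref{e-psi},
\[
|\psi(x)-\psi'(x)|\le3|\psi'(y)|\delta_j\le9\cdot2^j\delta_jM\le2^{-j}M/4 .
\]
This proves the claim.

\smallskip
\emph{Step 2: available sites force a resonance.} Let $\Omega_0$ be the event
that at least $\nu$ sites are available and $N_1=0$. Let $U\in\Omega_0$ and
let $y$ be available. Move $U_y$ into the set in (A3), obtaining $U'$. By (A2)
and \eqref{e-psi} we have $|g_y'|\ge\max(1,|g_y|)$, so \eqref{e-step1} holds
with $j=0$. As $N_1=0$ in $U$, Step~1 gives $\rk_0'(y)=1$. By Fubini's
theorem,
\[
\kappa f_-\,\PP\{\Omega_0,\ y\text{ available}\}
\le\PP\{y\text{ is $0$-loose and }\rk_0(y)=1\}.
\]
Summing over $y$ yields $\kappa f_-\nu\,\PP(\Omega_0)\le1$.

\smallskip
\emph{Step 3: resonances are unlikely.} If $N_1\ge1$, then one of the events
\[
\Omega_j=\{N_j\ge1,\ N_{j+1}\le|S|^{1/J}N_j\},\qquad1\le j\le J,
\]
occurs, since $N_{J+1}\le|S|$. Fix $j$, $y$ and all coordinates except
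$t=U_y$. Let $I$ be the set of $t$ for which $\Omega_j$ occurs and $y$ is
$j$-resonant. Suppose that $I$ is not empty. Choose $t_0\in I$ minimising
$N_j$, and put $\ell=1/(\lambda|g_y(t_0)|)\le2^j/\lambda$. For all $t$,
\begin{equation}\label{e-ratio}
\frac{|t-t_0|}\ell=\Big|\frac{g_y(t_0)}{g_y(t)}-1\Big|
=\frac{|\psi_{t_0}(y)-\psi_t(y)|}{|\psi_t(y)|}.
\end{equation}
For $t\in I$, \eqref{e-psi} gives
$|\psi_{t_0}(y)-\psi_t(y)|=\|\psi_{t_0}-\psi_t\|/\|u_y\|\le2^{j+1}T$. Hence
$|I|\le C\ell T/M$.

On the other hand, $I'=\{t\in[0,1]:|t-t_0|\le\ell/3\}$ has measure at least
$c\ell$. For $t\in I'$, \eqref{e-ratio} gives
$3/4\le|g_y(t)/g_y(t_0)|\le3/2$. So \eqref{e-step1} holds with $U_y=t_0$ and
$U_y'=t$, and by Step~1
\[
\rk_j'(y)\le N_{j+1}(t_0)\le|S|^{1/J}N_j(t_0).
\]
It follows that
\[
\int_I\frac{f(t)\,dt}{N_j}\le\frac{CT}M\,|S|^{1/J}
\int_0^1\frac{1\{y\text{ is $j$-loose}\}}{\rk_j(y)}\,f(t)\,dt .
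\]
Integrate over the other coordinates and sum over $y$. The left side becomes
$\PP(\Omega_j)$, and the integrals on the right add up to at most $1+\log|S|$.
Together with Step~2 this proves the proposition.
\end{proof}

\section{Proofs of the theorems}\label{s-proofs}

\begin{proof}[Proof of Theorem~\ref{t-loc}]
Choose $\lambda_c<\lambda''<\lambda'<\lambda$. There is $\theta<1$ such that
\begin{equation}\label{e-theta}
\EE(\rho+\lambda'U_o)^{-l}\le\theta\,\EE(\rho+\lambda''U_o)^{-l}
\qquad\text{for all }l\ge1 .
\end{equation}
Indeed, both expectations are at most $C\rho^{-l}/l$, and the event
$\{1/(2l)\le U_o\le1/l\}$ contributes at least $c\rho^{-l}/l$ to their
difference.

Let $\Lambda$ be finite. Take the $s$-th power of \eqref{e-expansion} with
$x=o$ and apply Lemma~\ref{l-links} with the present $\lambda'$. Enlarge the
families of walks by requiring them to avoid only $K_1\cup\dots\cup K_j$
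instead of $\cT$. Their weights $w^\circ$ do not depend on the potential in
this union. So we can integrate over $K_1,K_2,\dots$ as in
Proposition~\ref{p-upper}, and $K_i$ contributes $C\eps^{-2}(f_+\eps)^{|K_i|}$.

For each triple $(K_i,a_i,b_i)$ fix a simple path in $K_i$ from $a_i$ to
$b_i$. These paths join the walks of the links to a single walk $\gamma$ from
$o$ to $y$. The product of the weights of the links is at most
\[
C^{1+\sum_i|K_i|}\,(1-c_2\eps)^{|\gamma|}\,w_{\lambda'}(\gamma).
\]
The walk $\gamma$ visits $K_i$ only along the inserted path. Hence $\gamma$
and the unordered family $\{K_i\}$ determine the whole term. Let $r(\gamma)$
be the number of distinct vertices of $\gamma$. The $K_i$ are disjoint and all
meet $\gamma$, so the sum over the families is bounded by
\[
\Big(1+\sum_{K\ni o,\ |K|\ge5}C^{|K|}\eps^{|K|-2}\Big)^{r(\gamma)}
\le(1+C\eps^3)^{r(\gamma)}.
\]
By \eqref{e-theta} and independence,
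$\EE w_{\lambda'}(\gamma)\le\theta^{r(\gamma)-1}\EE w_{\lambda''}(\gamma)$.
Fix $\eps$ with $\theta(1+C\eps^3)\le1$. Letting $\Lambda\uparrow\Gamma$ we
obtain, for $0\le E\le E_0=c_0\eps$,
\[
\EE|G(o,y)|^s\le C\sum_{\gamma\colon o\to y}
(1-c_2\eps)^{|\gamma|}\,\EE w_{\lambda''}(\gamma).
\]
Since $|y|\le|\gamma|$ and $Z_n(\lambda'')\le1$ for all $n$, this gives
\eqref{e-fm} with $c=c_2\eps/2$.

As $(\sum_y|G(o,y)|^2)^{s/2}\le\sum_y|G(o,y)|^s$, for each $E\in[0,E_0]$ the
monotone limit $\lim_{\eta\searrow0}\sum_y|G(o,y)|^2$ is almost surely finite.
By the Simon--Wolff criterion \cite{SW}, this implies that the spectral
measure of $\delta_o$ is almost surely pure point in $[0,E_0]$. By translation
invariance the same holds for every $\delta_x$.
\end{proof}

For Theorem~\ref{t-ac} we need a zero-one law. It is a case of the results of
\cite{JL}, and we include the short argument.

\begin{lemma}\label{l-01}
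For almost every $E$, either $\Im G(x,x;E+i0)>0$ almost surely for all $x$, or
$\lim_{\eta\searrow0}\Im\sigma_y=0$ almost surely for all $y\ne o$.
\end{lemma}

\begin{proof}
The functions $G(x,y;\cdot)$ and $g_y$ are Borel transforms of non-zero finite
signed measures. So for almost every $E$ they have almost surely finite,
non-zero boundary values. Fix such an $E$ and let
$\Omega_x=\{\Im G(x,x;E+i0)=0\}$.

Suppose that $\Omega_y$ fails, and vary $v=\lambda U_y$. By \eqref{e-rankone},
$G(x,x;E+i0)$ is a non-constant M\"obius function of $v$ with a non-real pole.
It is therefore real for at most two real $v$. Thus
$\PP(\Omega_x\setminus\Omega_y)=0$, and all $\Omega_x$ coincide almost surely.
By ergodicity their probability is $0$ or $1$. In the second case all
$G(x,y;E+i0)$ are real, because the matrix $\Im G$ is positive semidefinite.
Then $g_y=G(y,y)-G(o,y)^2/G(o,o)$ and $\sigma_y=\lambda U_y-1/g_y$ have real
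boundary values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-ac}]
\emph{Step 1: an auxiliary percolation model.} For $\eps_*\in(0,1)$ and
$p\in(1,2]$ let $a_n(x,y)$ be the sum of $w_\lambda(\gamma)$ over the walks of
length $n$ from $x$ to $y$, computed with $\max(U,\eps_*)$ in place of $U$.
Put
\[
F_n=\sum_y\EE\,a_n(o,y)^p .
\]
Since $Z_n(\lambda)>1$ for some $n$, we can fix $\eps_*$ and $p$ such that
$F_n>1$ for this $n$. The matrices $a_n$ are non-increasing in $U$ and satisfy
$a_{n+n'}=a_na_{n'}$. By the Harris inequality, $F_{n+n'}\ge F_nF_{n'}$. The
non-zero entries of $a_n$ lie in $[(\rho+\lambda)^{-n},1]$. Fekete's lemma
gives
\[
\varphi:=\lim_n\tfrac1n\log F_n=\sup_n\tfrac1n\log F_n\in(0,\log k].
\]
Put $\xi=\varphi(p-1)/100$ and $D=f_+/(f_-\eps_*)$, and let $C_*$ be the
constant of Proposition~\ref{p-chain}. Splitting the values of $a_n$ into
$O(n)$ dyadic ranges, we can fix a large $n\ge100C_*/\varphi$ and
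$\alpha\in(0,1]$ such that
\begin{equation}\label{e-Delta}
\alpha\Delta\ge\alpha^p\Delta\ge e^{(\varphi-\xi)n},\qquad
\text{where }\Delta=\sum_y\PP\{a_n(o,y)\ge\alpha\}.
\end{equation}

A \emph{chain} of length $N$ is a sequence of vertices $x_0,\dots,x_N$. It is
\emph{open} if $a_n(x_{i-1},x_i)\ge\alpha$ for all $i$. Let $m_N(y)$ be the
number of open chains of length $N$ from $o$ to $y$. The Harris inequality and
the bound $\alpha^Nm_N(y)\le a_{nN}(o,y)$ give
\begin{equation}\label{e-moments}
\Delta^N\le\sum_y\EE m_N(y)\le\sum_y\EE m_N(y)^p
\le\alpha^{-pN}e^{\varphi nN}\le(e^{\xi n}\Delta)^N .
\end{equation}
The event that a chain is open is decreasing and depends only on
$\max(U,\eps_*)$. So each of its non-empty one-dimensional sections contains
$[0,\eps_*]$. Therefore $\PP$ conditioned on this event belongs to $\cQ(D)$.

Now fix $\eps$ so small that Propositions~\ref{p-upper} and~\ref{p-chain} and
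Lemma~\ref{l-plant} apply, and put $E_0=c_0\eps$. Suppose that the second
alternative of Lemma~\ref{l-01} holds at some $E\in(0,E_0]$. We shall derive a
contradiction. Take $r$, $\Theta$ and $I_x$ from Lemma~\ref{l-plant}. Fix an
integer $J\ge10(\log k)/\varphi$ and let $\delta=20^{-J}/100$. From now on $N$
is large,
\[
W=e^{\varphi nN},
\]
$\eta\le\min(\eta_0,\eps^3)$, and constants may depend on everything except
$N$ and $\eta$.

\smallskip
\emph{Step 2: choice of the set $S$.} Let $\mu(y)=\EE m_N(y)$ and
\[
L=(100e^{\xi nN})^{1/(p-1)}=CW^{1/100}.
\]
By \eqref{e-moments}, $\sum_y\EE[m_N(y);m_N(y)>L]\le\Delta^N/100$. Hence the
sites with
\begin{equation}\label{e-typical}
\EE[m_N(y);m_N(y)>L]\le\mu(y)/10
\end{equation}
have total $\mu$-mass at least $\frac9{10}\Delta^N$. Each of them has
$\mu(y)\le2L$, and $\mu$ is supported on at most $k^{nN}$ sites. Discarding
the sites with $|y|\le2r+1$ or $\mu(y)\le k^{-nN}$ costs mass
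$O(L)=o(\Delta^N)$. A dyadic decomposition then gives a number $\mu_0$ and a
set $Y$ of remaining sites such that $\mu\ge\mu_0$ on $Y$ and
$\mu_0|Y|\ge c\Delta^N/N$.

The kernel $\Psi(y,x)=(A\Phi)(y,x)+(A\Phi)(y^{-1},x^{-1})$ is bounded on
$\ell^2(\Gamma)$, so $\sum_{x,y\in Y}\Psi(y,x)\le C|Y|$. Retain each site of
$Y$ independently with a small probability $\pi$. Then delete the retained
sites $y$ for which the sum of $\Psi(y,x)$ over the other retained sites $x$
exceeds $\delta^s/(10\Theta)$. On average at most $C\pi^2|Y|$ sites are
deleted. Thus there is $S\subset Y$ with $|S|\ge c|Y|$ and
\begin{equation}\label{e-sparse}
\sum_{x\in S\setminus y}\Psi(y,x)\le\frac{\delta^s}{10\,\Theta}
\qquad\text{for all }y\in S.
\end{equation}

\smallskip
\emph{Step 3: the first moment.} Let $\cC_y$ be the event that there is an
open chain of length $N$ from $o$ to $y$ or from $y$ to $o$. Let $\cC_y^\circ$
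be the event that $\cC_y$ holds once $U$ is set to zero on $B_r\cup yB_r$. For
$y\in S$ let $\cG_y$ be the event that $\cC_y^\circ$ and \eqref{e-range} hold
and
\begin{gather}
|g_y|,\ |\tilde g_y|,\ |\tau_y|\le T_0,\qquad
|\tau_y|\ge\tau_0:=c_3(\alpha e^{-C_*})^N,\label{e-G1}\\
|u_y(x)|\le\delta\ \text{ and }\ |\tilde u_y(yx^{-1})|\le\delta
\qquad\text{for all }x\in S\setminus y.\label{e-G2}
\end{gather}
We claim that, for suitable constants $T_0$ and $c_3$,
\begin{equation}\label{e-first}
\PP(\cG_y)\ge c\mu_0/L .
\end{equation}

Condition $U$ on a given chain of length $N$ from $o$ to $y$ being open, and
form $\widehat U$ as in Lemma~\ref{l-plant}. Then $\widehat U\in\cC_y^\circ$.
Each of the following five statements fails with probability at most $1/10$.
\begin{enumerate}[(i)]
\item For $U$ we have $|G(o,y)|\ge(\alpha e^{-C_*})^N$. This is
Proposition~\ref{p-chain}.
\item Passing from $U$ to $\widehat U$ decreases $|G(o,y)|$ at most by a
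constant factor. This is Lemma~\ref{l-mobius}(c).
\item $\widehat U$ satisfies \eqref{e-range}. This is Lemma~\ref{l-plant}.
\item For $\widehat U$ the numbers $|G(o,o)|$, $|g_y|$, $|\tilde g_y|$,
$|\tau_y|$ are at most $T_0$. For the first three use \eqref{e-rankone} and
average over $\widehat U_o$ or $\widehat U_y$. For the last one use
Proposition~\ref{p-upper}(a).
\item $\widehat U$ satisfies \eqref{e-G2}. Indeed, by
Proposition~\ref{p-upper}(a) the expectation of
$|u_y(x)|^s+|\tilde u_y(yx^{-1})|^s$ is at most $\Theta\Psi(y,x)$, and
\eqref{e-sparse} applies.
\end{enumerate}
Since $G(o,y)=G(o,o)g_y\tau_y$, these statements together imply
$\widehat U\in\cG_y$. Now let $U$ have law $\PP$ and sum over the chains. We
get $\EE[m_N(y);\widehat U\in\cG_y]\ge\mu(y)/2$, where $m_N(y)$ is computed
from $U$. By \eqref{e-typical}, the probability that $\widehat U\in\cG_y$ is
at least $2\mu(y)/(5L)$. The law of $\widehat U$ is now $\PP$ conditioned on
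an event of fixed positive probability. This proves \eqref{e-first}.

Split $\cG_y$ according to whether $\|u_y\|\ge\|\tilde u_y\|$ or not. One of
the two cases carries at least half of $\sum_{y\in S}\PP(\cG_y)$. Translation
by $y^{-1}$ maps the pair $(o,y)$ to $(y^{-1},o)$. It turns $\cG_y$ into the
event $\cG_{y^{-1}}$ defined with $S^{-1}$ in place of $S$, and it exchanges
the two norms. So, after replacing $S$ by $S^{-1}$ if necessary, the variable
\[
X=\#\{y\in S:\ \cG_y\text{ occurs and }\|u_y\|\ge\|\tilde u_y\|\}
\]
satisfies
\begin{equation}\label{e-EX}
\EE X\ge\frac{c\Delta^N}{NL}.
\end{equation}

\smallskip
\emph{Step 4: the second moment.} This is a tree graph bound in the spirit of
\cite{AN}. Requiring $U\le\eps_*$ on $B_r\cup yB_r\cup y'B_r$ costs only a
constant factor. Hence
$\PP(\cC_y^\circ\cap\cC_{y'}^\circ)\le C\,\PP(\cC_y\cap\cC_{y'})$.

Suppose that open chains $\chi$ and $\chi'$ witness $\cC_y$ and $\cC_{y'}$.
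Follow $\chi'$ from its end $o$, and let $x$ be its last vertex within
distance $2n$ of a vertex of $\chi$. The variable $a_n(b,b')$ depends only on
the potential in $bB_n\cap b'B_n$. So the openness of $\chi$ and that of the
part of $\chi'$ between $x$ and $y'$ depend on disjoint sets of coordinates.
Given $\chi$, there are at most $(N+1)|B_{2n}|$ choices for $x$. By
\eqref{e-moments} and translation invariance, the expected number of open
chains of length $j$ with a given first vertex, or a given last vertex, is at
most $(e^{\xi n}\Delta)^j$. A union bound gives
\[
\EE X^2\le C\sum_{y,y'}\PP(\cC_y\cap\cC_{y'})\le CN^2(e^{\xi n}\Delta)^{2N}.
\]
Put $\nu=\EE X/2$. By \eqref{e-EX} and the Paley--Zygmund inequality, for
large $N$,
\begin{equation}\label{e-PZ}
\PP\{X\ge\nu\}\ge cN^{-4}L^{-2}e^{-2\xi nN}\ge2W^{-0.05}.
\end{equation}
Moreover, \eqref{e-Delta}, \eqref{e-EX} and $C_*\le\varphi n/100$ give
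\begin{equation}\label{e-flux}
\tau_0\nu\ge cN^{-1}W^{0.97}\ge W^{0.96}.
\end{equation}

\smallskip
\emph{Step 5: conclusion.} Let $M=W^{0.4}$, $T=1+T_0^2$ and
$\kappa=\tau_0/(4\lambda M)$. All estimates so far are uniform in $\eta$. By
our assumption on $E$, for given $N$ we can take $\eta$ so small that
\begin{equation}\label{e-real}
\Im\sigma_y\le\frac{\tau_0}{2M}\qquad\text{for all }y\in S\cup S^{-1},
\end{equation}
outside an event of probability $W^{-0.05}$.

If \eqref{e-real} holds, every site $y$ counted by $X$ is available. Indeed,
(A1) is contained in \eqref{e-G2}, and (A2) follows from \eqref{e-psi} and
\eqref{e-G1}. As for (A3), we have $M\le|\psi(y)|\le2M$ whenever
\[
\frac{|\tau_y|}{2M}\le\lambda U_y-\Re\sigma_y\le\frac{3|\tau_y|}{4M}.
\]
By \eqref{e-range} and \eqref{e-G1}, for large $N$ these values of $U_y$ form
a subinterval of $[0,1]$ of length at least $\kappa$.

Since $|S|^{1/J}\le k^{nN/J}\le W^{0.1}$, Proposition~\ref{p-count} together
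with \eqref{e-PZ} and \eqref{e-flux} yields
\[
W^{-0.05}\le CW^{-0.56}+CNW^{-0.3}.
\]
This is false for large $N$. Hence the first alternative of Lemma~\ref{l-01}
holds for almost every $E\in[0,E_0]$. By Fubini's theorem this is the first
claim of the theorem.

It remains to exclude singular spectrum, for which we use the argument of
\cite{SW}. Write $G(x,x)=(\lambda U_x-\sigma)^{-1}$. The singular part of the
spectral measure of $\delta_x$ is carried by the energies at which
$|G(x,x;E+i\eta)|\to\infty$, and at these energies $\sigma(E+i0)$ is real. The
set of $E\in[0,E_0]$ with real $\sigma(E+i0)$ does not depend on $U_x$, and we
have shown that it is almost surely Lebesgue null. The spectral measure
averaged over $U_x$ is absolutely continuous. So this set has spectral measure
zero almost surely, for every $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-amenable}]
If $\Gamma$ is amenable, then $Z_n(\lambda)\le(k/\rho)^n=1$, so $\lambda_c=0$.
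Otherwise $\rho<k$, and Jensen's inequality gives
$Z_1(\lambda)\ge k/(\rho+\lambda\EE U_o)$, which implies the lower bound. On a
graph of bounded degree the whole spectrum is pure point for large $\lambda$,
see \cite{AM,Tautenhahn}. In view of Theorem~\ref{t-ac} this shows
$\lambda_c<\infty$. The last claim follows from Theorems~\ref{t-loc}
and~\ref{t-ac}.
\end{proof}

\end{document}
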